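\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[linktocpage=true]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\WD}{\operatorname{WD}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\et}{\operatorname{\acute{e}t}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
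\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The weight-monodromy conjecture for symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the weight-monodromy conjecture, for $\ell$-adic and for Hyodo-Kato cohomology, for every smooth projective variety over a $p$-adic field which carries a symplectic form. This includes hyperk\"ahler varieties of arbitrary deformation type. For these we also show that the Weil-Deligne representations in each degree are independent of $\ell$, including $\ell=p$, after a finite extension of the base field, and over the base field itself when the monodromy on $H^2$ vanishes. The main tool is a trace identity for the Looijenga-Lunts-Verbitsky algebra, which carries information on Frobenius slopes from crystalline to $\ell$-adic cohomology.
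\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this article we study the local Galois representations attached to symplectic varieties. We show that, for a hyperk\"ahler variety, the monodromy operator and the Frobenius weights in all degrees come from one orthogonal Lie algebra acting faithfully on $H^2$. From this we deduce the weight-monodromy conjecture and results on independence of $\ell$.

Let $K$ be a finite extension of $\Q_p$ whose residue field has $q$ elements. Fix an algebraic closure $\overline K$, with completion $C$. Write $\mathcal G_K=\Gal(\overline K/K)$, and let $W_K\subset\mathcal G_K$ be the Weil group. For a smooth projective variety $X$ over $K$ and any prime $\ell$, we denote by $D^i_\ell(X)$ the Weil-Deligne representation over $\Qlb$ attached to $H^i_{\et}(X_{\overline K},\Q_\ell)$. By the semistable comparison theorem (\cite{Tsu99}, \cite{Bei13}), $D^i_p(X)$ is obtained from the Hyodo-Kato cohomology $H^i_{\rm HK}(X_{\overline K})$ by extension of scalars.

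\subsection{Weight-monodromy conjecture for symplectic varieties}

The following conjecture is due to Deligne \cite{Del71} for $\ell\ne p$. For its $p$-adic form see \cite{Mok93}.

\begin{conj}\label{conj}
Let $X$ be a smooth projective variety over $K$. Then $D^i_\ell(X)$ is pure of weight $i$. That is, for every $j\geq0$ the $j$-th power of the monodromy operator $N$ maps the part of Frobenius weight $i+j$ isomorphically onto the part of Frobenius weight $i-j$.
\end{conj}

The conjecture holds for abelian varieties (\cite{Gro72}, \cite{CI99}) and in degrees $i\le2$ (\cite{RZ82}, \cite{Mok93}, \cite{Nak06}, \cite{dJ96}). Ito proved it for varieties uniformized by the Drinfeld space \cite{Ito05}. Scholze proved it for complete intersections in toric varieties when $\ell\neq p$ \cite{Sch12}, and Binda, Kato and Vezzani did so when $\ell=p$ \cite{BKV25}. In general it is open.

Four deformation types, or series of types, of hyperk\"ahler varieties are known: $\mathrm{K3}^{[n]}$, $\mathrm{Kum}_n$, $\mathrm{OG6}$ and $\mathrm{OG10}$. Their Andr\'e motives are abelian (\cite{Sol22}, \cite{FFZ21}), so for them Conjecture \ref{conj} reduces to the case of abelian varieties. The arithmetic monodromy of these varieties is studied by Ito, Ito, Koshikawa, Takamatsu and Zou in \cite{IIKTZ25}. The proofs that the motives are abelian start from an explicit member of each deformation class, and hyperk\"ahler varieties have not been classified in any dimension greater than two. Our main result does not depend on a classification.

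\begin{thm}[Theorem \ref{main}]\label{intro1}
Let $X$ be a smooth projective variety over $K$. Suppose that some finite \'etale cover of $X_{\overline K}$ carries an everywhere nondegenerate $2$-form. Then $D^i_\ell(X)$ is pure of weight $i$ for all $i$ and all primes $\ell$, including $\ell=p$.
\end{thm}

\begin{rem}
(1) There is no hypothesis on $p$, on the reduction of $X$, or on its second Betti number.

(2) We do not show that the motive of $X$ is abelian. The method gives nothing for strict Calabi-Yau varieties, which are the remaining factors in the Beauville-Bogomolov decomposition.
\end{rem}

\subsection{Independence of \texorpdfstring{$\ell$}{l}}

Let $K'/K$ be a finite extension. We say that the family $(D^i_\ell(X))_\ell$, indexed by all primes, is \emph{compatible over $K'$} if the following two conditions hold. The trace of each $w\in W_{K'}$ is a rational number independent of $\ell$. The Frobenius semisimplifications of the restrictions to $W_{K'}$ become isomorphic for any choice of isomorphisms $\Qlb\simeq\CC$. Fontaine's conjecture $C_{\rm WD}$ \cite{Fon94} predicts compatibility over $K$. For results on motives of abelian type, see the work of Noot \cite{Noo13} and of Kisin and Zhou \cite{KZ25}.

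\begin{thm}[Theorem \ref{indep}]\label{intro2}
Let $X$ be a hyperk\"ahler variety over $K$.

(1) There is a finite extension $K'/K$ over which $(D^i_\ell(X))_\ell$ is compatible for every $i$.

(2) Suppose that $N=0$ on $D^2_\ell(X)$ for one prime $\ell$. Then $N=0$ on $D^i_\ell(X)$ for all $i$ and $\ell$, and we may take $K'=K$. In particular $H^i_{\et}(X_{\overline K},\Q_p)$ is potentially crystalline for all $i$.
\end{thm}

\begin{rem}
When $N\neq0$ this falls short of $C_{\rm WD}$. Our argument determines the Frobenius eigenvalues only up to roots of unity, and we cannot take $K'=K$ in that case.
\end{rem}

\subsection{The proof of the weight-monodromy conjecture}

The essential case is that of a hyperk\"ahler variety $X$. By Verbitsky \cite{Ver96} and Looijenga and Lunts \cite{LL97}, a spin group attached to $H^2(X)$ acts on the whole cohomology. This action is normalized by the Galois group, but it is not known to be given by algebraic cycles. There are four steps.

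\begin{itemize}
\item Separating the spin part: every Galois element acts as a product of a scalar in each degree, an element of the spin group, and an operator $t$ which commutes with the spin group. The operators $t$ define a representation $\tau$, which we call the defect representation. It is an elementary form of the defect group of Floccari, Fu and Zhang \cite{FFZ21}.

\item The $p$-adic defect: the Hodge grading comes from the first two factors. So $\tau$ has Hodge-Tate weights zero, and by a theorem of Sen its $p$-adic realization is potentially unramified. Sen's theory is combined with the Looijenga-Lunts-Verbitsky algebra in this way in \cite{IIKTZ25}.

\item Passing from $p$ to $\ell$ at good reduction: the theorem of Katz and Messing does not apply to $\tau$ directly. However, the identity (\ref{trace}) expresses the sum of the squares of the slopes of $t$ through the characteristic polynomials of Frobenius on the groups $H^i(X)$. This sum is therefore independent of $\ell$, and it is zero for $\ell=p$. It follows that the eigenvalues of $t$ are roots of unity.

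\item Passing to bad reduction: we spread $X$ out and apply the Chebotarev density theorem, which gives the same conclusion for every Galois element. Then the monodromy operator and the centered weight grading lie in the orthogonal Lie algebra. The conjecture for $H^2$ says that they belong to an $\mathfrak{sl}_2$-triple, and this triple acts in every degree.
\end{itemize}

The closest earlier result to the last two steps is due to Tang and Zou \cite{TZ26}. They prove the Mumford-Tate conjecture up to semisimplification for hyperk\"ahler varieties with $b_2\geq4$, using the Looijenga-Lunts-Verbitsky algebra and Frobenius tori. For $b_2\geq4$, our Theorem \ref{defect} should be regarded as a form of their result. We give a direct proof, which covers $b_2=3$ as well. The use of Newton slopes to control $\ell$-adic monodromy groups goes back to Serre and to Pink \cite{Pin98}.

\subsection{Structure of the article}

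Section 2 collects the results that we use on Weil-Deligne representations and on hyperk\"ahler varieties.

In Section 3 we construct the defect representation and prove the trace identity. This section is pure linear algebra.

In Section 4 we show that Galois elements act on the defect representation with roots of unity as eigenvalues.

Theorems \ref{intro1} and \ref{intro2} are proved in Section 5. The appendix contains an elementary lemma on the weights of the spin representation, which is needed only for Theorem \ref{intro2}.

\subsection*{Notation and conventions}

The degree map $\deg:W_K\to\Z$ sends geometric Frobenius elements to $1$, and $\varphi\in W_K$ denotes an element of degree $1$. A Weil number of weight $m\in\Z$ is an algebraic number all of whose complex conjugates have absolute value $q^{m/2}$. The letter $\Omega$ denotes an algebraically closed field of characteristic $0$. For each $p$-adic field $K$ under consideration we fix an abstract isomorphism $\overline K\simeq\CC$.

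\section{Preliminaries}

In this section we state the known results on which the proofs rely.

\subsection{Weil-Deligne representations}

A Weil-Deligne representation over $\Omega$ is a finite dimensional vector space $D$, with a homomorphism $r:W_K\to\GL(D)$ which is trivial on an open subgroup of inertia, and an endomorphism $N$ such that
\begin{equation}\label{wd}
r(w)Nr(w)^{-1}=q^{-\deg w}N.
\end{equation}

\begin{defn}
We say that $D$ is \emph{pure of weight $i$} if the eigenvalues of $r(\varphi)$ are Weil numbers and $N^j:D_{i+j}\to D_{i-j}$ is bijective for all $j\geq0$. Here $D_m$ is the sum of the generalized eigenspaces for the eigenvalues of weight $m$.
\end{defn}

\begin{lem}[{\cite[1.6, 1.7]{Del80}, \cite[Lemma 1.4]{TY07}}]\label{purity}
Purity does not depend on $\varphi$ and can be checked after a finite extension of $K$. Purity of a given weight passes to direct sums and direct summands. The tensor product of pure representations of weights $i$ and $i'$ is pure of weight $i+i'$. Two pure representations with the same traces on $W_K$ have isomorphic Frobenius semisimplifications.
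\end{lem}

Let $M$ be a continuous $\Q_\ell$-representation of $\mathcal G_K$, assumed to be de Rham if $\ell=p$. It has an associated Weil-Deligne representation $\WD(M)$ over $\Qlb$, see \cite{Fon94}. The functor $\WD$ is an exact faithful tensor functor, normalized so that $r(\varphi)=q$ on $\WD(\Q_\ell(-1))$. It has the following property.

\begin{lem}\label{samepoly}
Suppose that $\ell\neq p$, or that inertia acts on $M$ through a finite quotient. Then $r(\varphi)$ on $\WD(M)$ and $\varphi$ on $M$ have the same characteristic polynomial.
\end{lem}

We will use Weil-Deligne representations with values in a group.

\begin{lem}\label{groupwd}
Let $G$ be a linear algebraic group over $\Q_\ell$, and let $\rho:\mathcal G_K\to G(\Q_\ell)$ be a continuous homomorphism. If $\ell=p$, assume that $\rho$ is de Rham in a faithful representation. Then there are a homomorphism $r:W_K\to G(\Qlb)$ and an element $N\in\Lie G\otimes\Qlb$ satisfying (\ref{wd}), such that $\WD(\xi\circ\rho)\simeq(\xi\circ r,d\xi(N))$ for every algebraic representation $\xi$ of $G$.
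\end{lem}

\begin{proof}
The space underlying $\WD(\xi\circ\rho)$ is a fiber functor over $\Qlb$ on the category of representations of $G$. As $\Qlb$ is algebraically closed, it is isomorphic to the standard fiber functor \cite[II, Theorem 3.2]{DMOS82}. The operators $r(w)$ are tensor automorphisms of this functor and $N$ is a tensor derivation, so they come from $G$ and from $\Lie G$.
\end{proof}

\subsection{Cohomology of varieties over \texorpdfstring{$K$}{K}}

\begin{thm}\label{known}
Let $X$ be a smooth projective variety over $K$. In each statement $\ell$ runs through all primes, including $p$.

(1) If $i\le2$, or if $X$ is an abelian variety, then $D^i_\ell(X)$ is pure of weight $i$.

(2) Suppose that $X$ has a smooth projective model over the ring of integers of $K$. Then the characteristic polynomial of $r(\varphi)$ on $D^i_\ell(X)$ has integer coefficients and is independent of $\ell$. Its roots are Weil numbers of weight $i$.

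(3) For $w\in W_K$ of positive degree, $\sum_i(-1)^i\Tr(r(w)\mid D^i_\ell(X))$ is a rational number independent of $\ell$.

(4) After replacing $K$ by a finite extension, $r$ is unramified on all the $D^i_\ell(X)$, and there is a nonzero polynomial in $\Q[T]$ which vanishes at the eigenvalues of $r(\varphi)$ for all $i$ and $\ell$.

(5) If $X$ is an abelian variety, then the characteristic polynomial of $r(\varphi)$ on $D^1_\ell(X)$ has rational coefficients and is independent of $\ell$.
\end{thm}

\begin{proof}
For abelian varieties, and hence for $i=1$, (1) is due to \cite{Gro72} and \cite{CI99}. For this and for (5) see also \cite[Proposition 2.8.1]{BCGP21}. For semistable surfaces, (1) is proved in \cite{RZ82} when $\ell\ne p$, and in \cite{Mok93} and \cite{Nak06} when $\ell=p$. In general $H^2(X)$ is, after a finite extension, a direct summand of $H^2$ of a semistable surface, by the hard Lefschetz theorem and \cite{dJ96}.

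Statement (2) follows from \cite{Del80}, \cite{KM74} and the crystalline comparison theorem. Statement (3) is \cite[Theorems B and D]{Och99}. For (4), take a projective strictly semistable alteration \cite{dJ96}. By the weight spectral sequences of \cite{RZ82} and \cite{Mok93}, the eigenvalues occur in Tate twists of the cohomology of the strata of its special fiber. By \cite{KM74} these form a finite set independent of $\ell$.
\end{proof}

\subsection{Hyperk\"ahler varieties}

A smooth projective variety $X$ over a field of characteristic $0$ is \emph{hyperk\"ahler} if it is geometrically connected and geometrically simply connected, and $H^0(X,\Omega^2_X)$ is a line spanned by an everywhere nondegenerate form. We write $2n$ for its dimension.

Let $X$ be a complex hyperk\"ahler variety with an ample class $h$, and put $V=H^2(X,\Q)$. Then $\dim V\geq3$. The Beauville-Bogomolov form $Q$ is a nondegenerate quadratic form on $V$ with $Q(h)\ne0$. It satisfies the Fujiki relation (\cite{Bea83}, \cite{Fuj87})
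\begin{equation}\label{fujiki}
a^{2n}=\left(Q(a)/Q(h)\right)^n h^{2n},\qquad a\in V.
\end{equation}

\subsubsection{The Looijenga-Lunts-Verbitsky algebra}

Let $A=\bigoplus_{i=0}^{4n}A^i$ be a finite dimensional graded commutative algebra over a field $F$ of characteristic $0$. Let $\theta$ be the operator which is multiplication by $i$ on $A^i$. An element $a\in A^2$ is a Lefschetz element if multiplication $L_a$ by $a$ is part of an $\mathfrak{sl}_2$-triple $(L_a,\theta-2n,\Lambda_a)$. The operator $\Lambda_a$ is then unique. Let $\mathfrak g\subset\operatorname{End}(A)$ be the graded Lie algebra generated by all these $L_a$ and $\Lambda_a$, and put
$$\s(A):=[\mathfrak g_0,\mathfrak g_0].$$
An isomorphism of graded algebras $A\simeq A'$ carries $\s(A)$ to $\s(A')$. The construction also commutes with extension of the field $F$. Indeed, the Lefschetz elements form a Zariski open subset of $A^2$, its $F$-points are dense in it, and $a\mapsto\Lambda_a$ is a regular map on it.

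\begin{thm}[{\cite{Ver96}, \cite[Section 4]{LL97}; see also \cite[Section 2]{GKLR22}}]\label{llv}
Let $X$ be a complex hyperk\"ahler variety and $H=H^*(X,\Q)$.

(1) Restriction to $V$ is an isomorphism $\s(H)\xrightarrow{\simeq}\so(V,Q)$.

(2) The operator $\delta$ which is multiplication by $a-b$ on $H^{a,b}(X)$ belongs to $\s(H)\otimes\CC$.
\end{thm}

\subsubsection{The Kuga-Satake variety}

The next result is used only for Theorem \ref{intro2}. Andr\'e showed that the Kuga-Satake correspondence is motivated when $b_2\ge4$ \cite{And96}, following Deligne's treatment of K3 surfaces \cite{Del72}. Together with Deligne's theorem on Hodge cycles on abelian varieties \cite[I]{DMOS82}, this gives the following.

\begin{thm}\label{ks}
Let $X$ be a hyperk\"ahler variety over $K$ with $b_2\geq4$. Let $U\subset H^2(X(\CC),\Q)$ be the orthogonal complement of an ample class defined over $K$, and let $C^+(U)$ be its even Clifford algebra. After a finite extension of $K$, there is an abelian variety $B$ over $K$ with $H^1(B(\CC),\Q)=C^+(U)$ and with the following property. For every $\ell$, the group $\mathcal G_K$ acts on $H^1_{\et}(B_{\overline K},\Q_\ell)$ by left multiplication through a homomorphism $\mathcal G_K\to\GSpin(U)(\Q_\ell)$, and this homomorphism lifts the action on $U\otimes\Q_\ell(1)$.
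\end{thm}

\section{The defect representation}

Let $X$ be a hyperk\"ahler variety over $K$, and let $h$ be the class of an ample line bundle on $X$. Put $H=H^*(X(\CC),\Q)$ and $V=H^2$. In this section we split each automorphism of $H$ preserving the line $\Q h$ into a part which is visible on $V$ and a remainder.

\subsection{The spin action}

It is convenient to use a quadratic space of odd dimension. We put
$$W:=\begin{cases}V&\text{if $\dim V$ is odd},\\ h^{\perp}&\text{if $\dim V$ is even}.\end{cases}$$
Then $\dim W$ is odd and at least $3$, so $\so(W)$ is absolutely simple. By Theorem \ref{llv}(1) we have inclusions
$$\so(h^\perp)\subset\so(W)\subset\so(V)=\s(H),$$
where $\so(h^\perp)$ is the annihilator of $h$. The action of $\so(W)$ integrates to an action of $\Spin(W)$ on $H$ which preserves the grading. For a scalar $z$, we write $z^\theta$ for the operator which is $z^i$ on $H^i$.

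\begin{lem}\label{sign}
The nontrivial element of the kernel of $\Spin(W)\to\SO(W)$ acts on $H$ as $(-1)^\theta$.
\end{lem}

\begin{proof}
The operator $\delta$ kills $h$, so it lies in $\so(W)_\CC$. Its eigenvalues on $W_\CC$ are $2,0,\dots,0,-2$. Hence it is the derivative of the cocharacter $z\mapsto\operatorname{diag}(z^2,1,\dots,1,z^{-2})$ of $\SO(W)_\CC$. This cocharacter lifts to a cocharacter $\mu$ of $\Spin(W)_\CC$, while its square root does not lift. So $\mu(-1)$ is the nontrivial element of the kernel. It acts on $H^{a,b}$ by $(-1)^{a-b}$.
\end{proof}

\subsection{Definition and properties}

Let $G$ be the algebraic group over $\Q$ of automorphisms of the graded algebra $H$ which preserve the line $\Q h$. Define $\nu:G\to\Gm$ by $gh=\nu(g)h$.

\begin{lem}\label{orth}
For $g\in G(\Omega)$, the operator $\nu(g)^{-1}g$ is an isometry of $V_\Omega$ which preserves $W_\Omega$.
\end{lem}

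\begin{proof}
Applying $g$ to (\ref{fujiki}) gives $Q(ga)^n=\nu(g)^{2n}Q(a)^n$ as polynomials in $a$. Therefore $Q\circ g=\zeta\nu(g)^2Q$ for an $n$-th root of unity $\zeta$. Evaluating at $h$ shows that $\zeta=1$. The isometry $\nu(g)^{-1}g$ fixes $h$, so it preserves $W_\Omega$.
\end{proof}

Let $\varepsilon(g)=\pm1$ be the determinant of $\nu(g)^{-1}g$ on $W$. Since $\dim W$ is odd, we obtain a homomorphism
$$\pi:G\to\SO(W),\qquad \pi(g)=\varepsilon(g)\nu(g)^{-1}g|_W.$$

\begin{lem}\label{factor}
Let $g\in G(\Omega)$. Choose $z\in\Omega$ with $z^2=\nu(g)$, and a lift $s\in\Spin(W)(\Omega)$ of $\pi(g)$. Define $t\in\GL(H_\Omega)$ by
\begin{equation}\label{gst}
g=z^\theta\, s\, t.
\end{equation}
Then $t$ preserves the grading and commutes with $\Spin(W)$, and its eigenvalues on $V_\Omega$ are $\pm1$. It is independent of the choices up to multiplication by $(-1)^\theta$.
\end{lem}

\begin{proof}
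Let $x\in\so(W)_\Omega$. Since $g$ is an automorphism of the graded algebra, $gxg^{-1}$ lies in $\s(H)_\Omega$. So does $sxs^{-1}$, and the two have the same restriction to $V_\Omega$. By Theorem \ref{llv}(1) they are equal. Hence $t$ commutes with $\so(W)_\Omega$, and so with the connected group $\Spin(W)$. It acts by $\varepsilon(g)$ on $W$ and trivially on the orthogonal complement of $W$ in $V$. The last claim follows from Lemma \ref{sign}.
\end{proof}

To remove the sign ambiguity, put $E:=\bigoplus_iH^i\otimes H^i$.

\begin{defn}
The \emph{defect representation} is the map $\tau:G\to\GL(E)$ given by $\tau(g)=t\otimes t$.
\end{defn}

\begin{lem}\label{tau}
(1) The map $\tau$ is a homomorphism of algebraic groups over $\Q$.

(2) For $x\in\Lie G\otimes\Omega$, we have $d\tau(x)=0$ if and only if $x=\frac12d\nu(x)\theta+d\pi(x)$ as operators on $H_\Omega$.
\end{lem}

\begin{proof}
By Lemma \ref{sign}, the action of $\Gm\times\Spin(W)$ on $E$ by $(z^\theta s)^{\otimes2}$ factors through the isogeny to $\Gm\times\SO(W)$ which squares the first coordinate. Call the resulting representation $\sigma$. Then
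$$\tau(g)=\sigma(\nu(g),\pi(g))^{-1}(g\otimes g).$$
This is a morphism defined over $\Q$. It is multiplicative because each $\tau(g)$ commutes with the image of $\sigma$.

For (2), put $x'=x-\frac12d\nu(x)\theta-d\pi(x)$. Then $d\tau(x)=x'\otimes1+1\otimes x'$ on $H^i\otimes H^i$. In characteristic $0$ this vanishes if and only if $x'$ vanishes on $H^i$.
\end{proof}

\begin{rem}\label{intrinsic}
(1) The eigenvalues of $\tau(g)$ are products of two eigenvalues of $t$, and they include the square of every eigenvalue of $t$. So they are all roots of unity, or all units for a given valuation, if and only if the same is true for $t$.

(2) By (\ref{fujiki}), the graded algebra $H_\Omega$ determines $Q$ up to a scalar. Hence the eigenvalues of $\tau(g)$ depend only on the isomorphism class of the triple $(H_\Omega,\Omega h,g)$.
\end{rem}

\subsection{The trace identity}

Let $\lambda:\Omega^\times\to\Q$ be a group homomorphism. For an automorphism $g$ of a finite dimensional $\Omega$-vector space, let $\lambda(g)$ be the operator which is multiplication by $\lambda(\alpha)$ on the generalized eigenspace of each eigenvalue $\alpha$. It commutes with every operator that commutes with $g$. If $g$ and $g'$ commute, then $\lambda(gg')=\lambda(g)+\lambda(g')$. For $g\in G(\Omega)$ we put
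$$\lambda_0(g):=\lambda(g)-\tfrac12\lambda(\nu(g))\,\theta.$$

The Lie algebra $\so(W)$ is absolutely simple, so its invariant quadratic forms are proportional. Hence there is $c\in\Q$ such that
\begin{equation}\label{index}
\Tr(x^2\mid H)=c\,\Tr(x^2\mid V)\qquad\text{for all }x\in\so(W).
\end{equation}

\begin{prop}\label{identity}
Write $g=z^\theta st$ as in (\ref{gst}). Then $\lambda(s)\in\so(W)_\Omega$ and $\lambda_0(g)=\lambda(s)+\lambda(t)$. Moreover,
\begin{equation}\label{trace}
\Tr(\lambda(t)^2\mid H)=\Tr(\lambda_0(g)^2\mid H)-c\,\Tr(\lambda_0(g)^2\mid V).
\end{equation}
\end{prop}

\begin{proof}
Let $T$ be a maximal torus of $\Spin(W)_\Omega$ containing the semisimple part $s_0$ of $s$. The map $\chi\mapsto\lambda(\chi(s_0))$ on the characters of $T$ is an element of $X_*(T)\otimes\Q\subset\Lie T$. This element acts on $H_\Omega$ as $\lambda(s)$, which proves the first claim. The second holds because the three factors in (\ref{gst}) commute.

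The operator $\lambda(t)$ commutes with $\so(W)_\Omega$. So the linear form $x\mapsto\Tr(x\lambda(t)\mid H)$ vanishes on commutators, and hence on all of $\so(W)_\Omega$. It follows that
$$\Tr(\lambda_0(g)^2\mid H)=\Tr(\lambda(s)^2\mid H)+\Tr(\lambda(t)^2\mid H).$$
By Lemma \ref{factor} we have $\lambda(t)=0$ on $V$, so $\lambda(s)=\lambda_0(g)$ on $V$. Now apply (\ref{index}) to $x=\lambda(s)$.
\end{proof}

For fixed $\lambda$, the right-hand side of (\ref{trace}) depends only on $\nu(g)$ and on the characteristic polynomials of $g$ on the spaces $H^i$. The left-hand side is a sum of squares of rational numbers.

\section{Arithmetic properties}

We keep the notation of Section 3, and identify $H^*_{\et}(X_{\overline K},\Q_\ell)$ with $H\otimes\Q_\ell$. The Galois action respects cup products, and $h$ spans a copy of $\Q_\ell(-1)$. We therefore have homomorphisms
$$\rho_\ell:\mathcal G_K\to G(\Q_\ell).$$
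Let $(r_\ell,N_\ell)$ be the associated pair from Lemma \ref{groupwd}. Note that $\nu(r_\ell(\varphi))=q$.

\subsection{The \texorpdfstring{$p$}{p}-adic defect}

\begin{prop}\label{sen}
The inertia group has finite image under $\tau\circ\rho_p$.
\end{prop}

\begin{proof}
Consider the graded $K$-algebra $A=\bigoplus_{a,b}H^b(X,\Omega^a_X)$, and let $\delta_A$ act by $a-b$ on the summand $H^b(X,\Omega^a_X)$. Hodge theory identifies $A\otimes_K\CC$ with $H_\CC$ as a bigraded algebra. So Theorem \ref{llv}(2) gives $\delta_A\in\s(A)$.

The Hodge-Tate decomposition
$$H\otimes C\simeq\bigoplus_{a,b}H^b(X,\Omega^a_X)\otimes_KC(-a)$$
is compatible with cup products (\cite{Tsu99}, \cite{Bei13}). After choosing a generator of $\Z_p(1)$, it is an isomorphism of graded algebras $H_C\simeq A\otimes_KC$. It carries $\delta_A$ to an element $\delta'\in\s(H)_C$. The class $h$ lies in the summand with $a=b=1$, so $\delta'h=0$. Thus $\delta'\in\so(W)_C$.

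Let $\mu:\Gm\to G_C$ be the Hodge-Tate cocharacter, which has weight $a$ on the summand indexed by $(a,b)$. Its derivative is $x=\frac12(\theta+\delta')$. We have $d\nu(x)=1$ and $d\pi(x)=\frac12\delta'$, so $d\tau(x)=0$ by Lemma \ref{tau}(2). The Hodge-Tate grading is compatible with tensor products, duals and subquotients. Hence $\tau\circ\rho_p$ is Hodge-Tate with cocharacter $\tau\circ\mu$, which is trivial. By Sen's theorem \cite{Sen73}, inertia has finite image in a Hodge-Tate representation all of whose weights are zero.
\end{proof}

\subsection{The case of good reduction}

\begin{prop}\label{good}
Suppose that $X$ has a smooth projective model over the ring of integers of $K$, and let $\ell\neq p$. Then the eigenvalues of $\tau(\rho_\ell(\varphi))$ are roots of unity.
\end{prop}

\begin{proof}
Factor the elements $g=\rho_\ell(\varphi)\in G(\Qlb)$ and $g'=r_p(\varphi)\in G(\Qpb)$ as in (\ref{gst}):
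$$g=z^\theta st,\qquad g'=(z')^\theta s't'.$$
Let $\beta$ be an eigenvalue of $t$. We show that $\beta$ is an algebraic number of absolute value $1$ at every place. By Kronecker's theorem it is then a root of unity, and Remark \ref{intrinsic}(1) gives the result.

(1) The places not above $p$. Let $\mathcal U\subset\Qlb^\times$ be the group of algebraic numbers which have absolute value $1$ at all archimedean places and at all finite places not above $p$. It contains $-1$ and is closed under taking square roots. Let $\alpha$ be an eigenvalue of $g$ on $H^i$. By Theorem \ref{known}(2), both $\alpha$ and its complex conjugate $q^i/\alpha$ are algebraic integers. Since $z^2=q$, we get $\alpha z^{-i}\in\mathcal U$.

In particular, the eigenvalues of $\pi(g)$ lie in $\mathcal U$. Twice any weight of $\Spin(W)$ is an integral combination of the weights of $W$. So the eigenvalues of $s$ on $H$ lie in $\mathcal U$. As $t=s^{-1}z^{-\theta}g$ is a product of commuting operators, $\beta\in\mathcal U$.

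(2) The places above $p$. Let $v:\Qpb^\times\to\Q$ be the $p$-adic valuation. By Proposition \ref{sen} and Lemma \ref{samepoly}, $\tau(g')$ has the same eigenvalues as $\tau(\rho_p(\varphi))$. The latter lies in a compact subgroup of $\GL(E\otimes\Q_p)$, so its eigenvalues are units. Therefore $v(t')=0$.

Let $\iota:\Qlb\to\Qpb$ be any field isomorphism, and put $\lambda=v\circ\iota$. We have $\nu(g)=\nu(g')=q$. By Theorem \ref{known}(2), $g$ and $g'$ have the same rational characteristic polynomial on each $H^i$. So the right-hand side of (\ref{trace}) takes the same value for $(g,\lambda)$ and for $(g',v)$. This gives
$$\Tr(\lambda(t)^2\mid H)=\Tr(v(t')^2\mid H)=0,$$
and hence $v(\iota(\beta))=0$. Every embedding $\Q(\beta)\to\Qpb$ extends to such an isomorphism $\iota$. So $\beta$ is a unit at all places above $p$.
\end{proof}

\subsection{The general case}

\begin{thm}\label{defect}
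Let $X$ be any hyperk\"ahler variety over $K$, and let $\ell$ be any prime. For every $\gamma\in\mathcal G_K$, the eigenvalues of $\tau(\rho_\ell(\gamma))$ are roots of unity. The same holds for the eigenvalues of $\tau(r_\ell(\varphi))$.
\end{thm}

\begin{proof}
Choose a finitely generated subring $R\subset K$, smooth over $\Z[1/\ell]$, such that $X$ descends to a smooth projective morphism $f:\mathcal X\to S=\operatorname{Spec}R$. After enlarging $R$, we may assume that $h$ comes from a relatively ample line bundle, and that the symplectic form extends to a relative $2$-form which is nondegenerate on every fiber. The geometric fundamental group and the Hodge numbers of the fibers are constant on the connected scheme $S_\Q$. So all fibers of characteristic $0$ are hyperk\"ahler.

The sheaves $R^if_*\Q_\ell$ form a lisse sheaf of graded algebras, and the line bundle defines a subsheaf $\Q_\ell(-1)\subset R^2f_*\Q_\ell$. Hence $\rho_\ell$ factors through a homomorphism
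$$\tilde\rho:\pi_1(S)\to G(\Q_\ell).$$

Let $x\in S$ be a closed point. Its residue field $k(x)$ is finite, of characteristic different from $\ell$. By smoothness, $x$ lifts to a point of $S$ with values in the ring of Witt vectors of $k(x)$. Let $L$ be the fraction field of this ring. Then $\mathcal X_L$ is a hyperk\"ahler variety with a smooth projective model. Smooth and proper base change identifies the $\ell$-adic cohomology algebra of $\mathcal X_{\overline L}$, with its polarization line and its Frobenius, with the triple
$$(H\otimes\Q_\ell,\ \Q_\ell h,\ \tilde\rho(\operatorname{Frob}_x)).$$
Apply Proposition \ref{good} to $\mathcal X_L$. By Remark \ref{intrinsic}(2), the eigenvalues of $\tau(\tilde\rho(\operatorname{Frob}_x))$ are roots of unity.

Only finitely many roots of unity have degree at most $\dim E$ over $\Q_\ell$. So the characteristic polynomial of $\tau\circ\tilde\rho$ takes finitely many values on Frobenius elements. These elements are dense in $\pi_1(S)$, by the Chebotarev density theorem \cite{Ser65}. By continuity, the characteristic polynomial takes no other values on $\pi_1(S)$. This proves the first claim. The second follows from Lemma \ref{samepoly}, which applies for $\ell=p$ by Proposition \ref{sen}.
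\end{proof}

\section{Applications}

We now deduce the two theorems of the introduction.

\subsection{The weight-monodromy conjecture}

\begin{thm}\label{main}
Let $X$ be a smooth projective variety over $K$. Suppose that some finite \'etale cover of $X_{\overline K}$ carries an everywhere nondegenerate $2$-form. Then $D^i_\ell(X)$ is pure of weight $i$ for all $i$ and all primes $\ell$.
\end{thm}

\subsubsection{The hyperk\"ahler case}

\begin{prop}\label{hk}
Let $X$ be a hyperk\"ahler variety over $K$, and let $\ell$ be any prime. Then $N_\ell\in\so(h^\perp)\otimes\Qlb$, and $D^i_\ell(X)$ is pure of weight $i$ for all $i$.
\end{prop}

\begin{proof}
We work over $\Qlb$. Put $N=N_\ell$, and write $g=r_\ell(\varphi)=z^\theta st$ as in (\ref{gst}).

(1) The monodromy operator. By (\ref{wd}) we have $gNg^{-1}=q^{-1}N$. Applying $\nu$ gives $d\nu(N)=0$, that is, $Nh=0$. Applying $\tau$ gives
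$$\tau(g)\,d\tau(N)\,\tau(g)^{-1}=q^{-1}d\tau(N).$$
By Theorem \ref{defect}, conjugation by $\tau(g)$ has only roots of unity as eigenvalues. So $d\tau(N)=0$. Lemma \ref{tau}(2) now shows that $N=d\pi(N)\in\so(W)$. As $Nh=0$, the first claim follows.

(2) The weight grading. The nonzero algebraic numbers having a positive power which is a Weil number form a subgroup $\mathcal W\subset\Qlb^\times$. The weight extends uniquely to a homomorphism $\mathcal W\to\Q$. Since $\Q$ is divisible, it extends further to a homomorphism $\lambda:\Qlb^\times\to\Q$. We have $\lambda(q)=2$.

By Theorem \ref{known}(1), the eigenvalues of $\pi(g)$ are Weil numbers. So the eigenvalues of $s$ lie in $\mathcal W$. Those of $t$ are roots of unity. Hence all eigenvalues of $g$ lie in $\mathcal W$, and $\lambda(t)=0$. By Proposition \ref{identity},
\begin{equation}\label{weights}
\lambda(g)=\theta+y,\qquad y:=\lambda(s)\in\so(W).
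\end{equation}
The relation $gNg^{-1}=q^{-1}N$ gives $[y,N]=-2N$.

(3) The $\mathfrak{sl}_2$-triple. By Theorem \ref{known}(1), $D^2_\ell(X)$ is pure of weight $2$. So $y$ has integer eigenvalues on $V$, and $N^j$ maps its $j$-eigenspace bijectively onto its $(-j)$-eigenspace. Both $y$ and $N$ vanish on the orthogonal complement of $W$, so the same is true on $W$. Consequently there is a unique $N^+\in\operatorname{End}(W)$ with
$$[y,N^+]=2N^+,\qquad[N^+,N]=y.$$
Let $*$ denote the adjoint for $Q$. The Lie algebra automorphism $u\mapsto-u^*$ of $\operatorname{End}(W)$ fixes $y$ and $N$. By uniqueness it fixes $N^+$. So $(N^+,y,N)$ is an $\mathfrak{sl}_2$-triple, possibly zero, in $\so(W)$.

(4) Conclusion. Each $H^i$ is a representation of $\so(W)$, and hence of this $\mathfrak{sl}_2$. So $y$ has integer eigenvalues on $H^i$, and $N^j$ maps its $j$-eigenspace bijectively onto its $(-j)$-eigenspace. By (\ref{weights}), the eigenvalues of $g$ on these two spaces are Weil numbers of weights $i+j$ and $i-j$. This is the purity of $D^i_\ell(X)$.
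\end{proof}

\subsubsection{The symplectic case}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{purity} we may replace $K$ by a finite extension, and assume that $X$ is geometrically connected. A variety with a nondegenerate $2$-form has trivial canonical bundle. By the Beauville-Bogomolov theorem \cite{Bea83}, $X_{\overline K}$ therefore has a finite \'etale cover $Y$ which carries a nondegenerate $2$-form and is a product of an abelian variety, hyperk\"ahler varieties, and strict Calabi-Yau varieties of dimension at least $3$.

A factor of the last kind has no nonzero $1$-forms or $2$-forms. Its tangent directions would lie in the kernel of every $2$-form on $Y$. So there is no such factor.

After enlarging $K$, the factors and the map $Y\to X$ are defined over $K$. By Theorem \ref{known}(1), Proposition \ref{hk} and the K\"unneth formula, $D^i_\ell(Y)$ is pure of weight $i$. The trace map shows that $D^i_\ell(X)$ is a direct summand of it.
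\end{proof}

\subsection{Independence of \texorpdfstring{$\ell$}{l}}

\begin{thm}\label{indep}
Let $X$ be a hyperk\"ahler variety over $K$.

(1) There is a finite extension $K'/K$ over which $(D^i_\ell(X))_\ell$ is compatible for every $i$.

(2) If $N=0$ on $D^2_\ell(X)$ for one prime $\ell$, then $N=0$ on $D^i_\ell(X)$ for all $i$ and $\ell$, and we may take $K'=K$.
\end{thm}

\begin{proof}
By Proposition \ref{hk} and Lemma \ref{purity}, compatibility follows once the traces are known to be rational and independent of $\ell$. There are four steps.

(a) Suppose first that $N_\ell=0$ for all $\ell$. Let $w\in W_K$ have degree $d>0$. Since $r_\ell$ has finite image on inertia, $r_\ell(w)^m=r_\ell(\varphi)^{dm}$ for some $m>0$. By purity, the eigenvalues of $r_\ell(w)$ on $H^i$ are Weil numbers of weight $di$. Theorem \ref{known}(3), applied to the powers of $w$, shows that
$$\prod_i\det(1-T\,r_\ell(w)\mid H^i)^{(-1)^i}$$
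lies in $\Q(T)$ and is independent of $\ell$. The factors are distinguished by the weights of their roots. So each of them is rational and independent of $\ell$.

Now let $w\in W_K$ be arbitrary. The sequence $\Tr(r_\ell(w\varphi^k)\mid H^i)$, $k\in\Z$, satisfies the linear recurrence given by the characteristic polynomial of $r_\ell(\varphi)$. This polynomial is rational, is independent of $\ell$, and has nonzero constant term. The terms with $k$ large are rational and independent of $\ell$, and hence so is the term with $k=0$. This proves compatibility over $K$.

(b) If $b_2=3$, then $\so(h^\perp)$ is the Lie algebra of a one-dimensional torus, so it has no nonzero nilpotent element. By Proposition \ref{hk}, $N_\ell=0$ for all $\ell$, and (a) proves the theorem.

(c) Suppose that $b_2\geq4$. We prove (1). Enlarge $K$ so that Theorem \ref{known}(4) and Theorem \ref{ks} hold over $K$, with $U=h^\perp$. Let $\Gamma$ be the quotient of $\CC^\times$ by the roots of unity. It is a $\Q$-vector space, and we write it additively. Choose a prime $\ell$ and an isomorphism $\iota:\Qlb\simeq\CC$, and use $\iota$ to map eigenvalues to $\Gamma$.

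Apply Lemma \ref{groupwd} to the homomorphism $\mathcal G_K\to\GSpin(U)(\Q_\ell)$. The eigenvalues of Frobenius on $\WD(U\otimes\Q_\ell(1))$ have images $\pm\xi_1,\dots,\pm\xi_m$ in $\Gamma$, where $m=\lfloor\dim U/2\rfloor$, together with one extra $0$ if $\dim U$ is odd. Over $\Qlb$, the representation $C^+(U)$ is a multiple of the spin representation of dimension $2^m$. When $\dim U$ is even, this means the sum of the two half-spin representations. So the eigenvalues of Frobenius on $D^1_\ell(B)$ have images
$$\zeta+\tfrac12(\pm\xi_1\pm\dots\pm\xi_m)$$
for some $\zeta\in\Gamma$, where each choice of signs occurs equally often. By Theorem \ref{known}(5), this multiset is independent of $(\ell,\iota)$. By Lemma \ref{sums}, so is the multiset $\{\pm\xi_1,\dots,\pm\xi_m\}$.

Write $r_\ell(\varphi)=z^\theta st$. We have just seen that the images in $\Gamma$ of the eigenvalues of $s$ on $W$ are independent of $(\ell,\iota)$. Let $T$ be a maximal torus of $\Spin(W)_\CC$. The semisimple part of $\iota(s)$ defines a Weyl group orbit in $X_*(T)\otimes\Gamma$. Since $\dim W$ is odd, the Weyl group consists of all signed permutations. So this orbit is determined by the images of the eigenvalues on $W$. In turn it determines the images of the eigenvalues of $s$ on each $H^i$. We also have $z^2=q$, and the eigenvalues of $t$ are roots of unity by Theorem \ref{defect}. Therefore the multiset of eigenvalues of $\iota(r_\ell(\varphi))$ on $H^i$ has an image in $\Gamma$ which is independent of $(\ell,\iota)$.

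By Theorem \ref{known}(4), all these eigenvalues lie in one number field. Let $e$ be the number of roots of unity in this field. Then the multiset of eigenvalues of $\iota(r_\ell(\varphi^e))$ on $H^i$ is independent of $(\ell,\iota)$. Since $\iota$ is arbitrary, this multiset is stable under all automorphisms of $\CC$. So the traces of all powers of $\varphi^e$ are rational and independent of $\ell$. As $r_\ell$ is unramified, we may take for $K'$ the unramified extension of degree $e$.

(d) It remains to prove (2). By (1), the vanishing of $N_\ell$ on $V$ does not depend on $\ell$. By Proposition \ref{hk}, $N_\ell$ lies in $\so(h^\perp)$, which acts faithfully on $V$. So if it vanishes on $V$ for one prime, then $N_\ell=0$ for all $\ell$. Now apply (a).
\end{proof}

\appendix

\section{Weights of the spin representation}

We prove here the elementary fact used in step (c) of the proof of Theorem \ref{indep}.

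\begin{lem}\label{sums}
Let $\Gamma$ be a $\Q$-vector space, and let $\zeta,\xi_1,\dots,\xi_m\in\Gamma$. The multiset of the $2^m$ elements $\zeta+\frac12(\pm\xi_1\pm\dots\pm\xi_m)$ determines the multiset $\{\pm\xi_1,\dots,\pm\xi_m\}$.
\end{lem}

\begin{proof}
Choose a total order on $\Gamma$ which is compatible with addition. After changing signs, we may assume that $\xi_j\geq0$ for all $j$. Subtracting the least element of the given multiset from all its elements, we obtain the sums $\sum_{j\in J}\xi_j$ for $J\subset\{1,\dots,m\}$. So we know the element
$$F=\prod_{j=1}^m(1+[\xi_j])$$
of the group ring $\Z[\Gamma]$, which is a domain.

Suppose that $m>0$. If the coefficient of $[0]$ in $F$ is greater than $1$, then some $\xi_j$ is $0$. Otherwise, the least positive element occurring in $F$ is the least of the $\xi_j$. In both cases $F$ determines one of its factors. We divide by this factor and conclude by induction on $m$.
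\end{proof}

\end{document}
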